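\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bd}{\mathbf d}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}
\newcommand{\ex}{\mathbf E}
\newcommand{\pr}{\mathbf P}
\newcommand{\eps}{\epsilon}
\newcommand{\tg}{\tilde g}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{Enumeration of graphs with given degrees\\ up to the Gale--Ryser bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find an asymptotic formula for the number of graphs with degree sequence $\bd=(d_1,\ldots,d_n)$, with relative error $O(1/M)$, where $M=\sum d_i$. The only hypothesis is that the Gale--Ryser inequalities, which are necessary for such a graph to exist, hold with a factor $1-\eps$ to spare. The formula is twice the Bethe approximation, divided by the square root of a determinant, and the order of its error is best possible. It applies to (i) all sequences with maximum degree $\Delta=o(\sqrt M)$; (ii) power-law sequences with any parameter $\gamma>2$; (iii) regular sequences of all densities; (iv) some sequences with $\Delta=\Theta(M)$. The heavy-tailed result of Gao and Wormald requires $\Delta=o(M^{3/5})$, and reaches $\gamma>5/2$ or $\gamma>1+\sqrt3$ according to the form of the tail.
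\end{abstract}

\section{Introduction}

Let $g(\bd)$ be the number of labelled simple graphs with degree sequence $\bd=(d_1,\ldots,d_n)$. We assume $d_1\ge\cdots\ge d_n\ge1$, and put
\[
M=\sum_{i=1}^n d_i,\qquad \Delta=d_1,\qquad \tau=\sum_{i\le\Delta}d_i .
\]

Asymptotic formulae for $g(\bd)$ were found by Bender and Canfield~\cite{BC} for bounded $\Delta$, by Bollob\'as~\cite{Bo} for slowly growing $\Delta$, by McKay~\cite{Mc} for $\Delta=o(M^{1/4})$, and by McKay and Wormald~\cite{MW2} for $\Delta=o(M^{1/3})$. Janson~\cite{J} treated $\sum d_i^2=O(M)$. Gao and Wormald~\cite{GW} refined the switching method so as to admit heavy tails. Their hypothesis is that a certain function $\xi$ of the degrees tends to $0$, which forces $\Delta=o(M^{3/5})$ and $\tau=o(M)$, and their relative error is $O(\sqrt\xi+1/M)$. Power laws observed in networks usually have $2<\gamma<3$. Their theorem covers $\gamma>5/2$ when the degrees are cut off at order $n^{1/\gamma}$, and $\gamma>1+\sqrt3$ when the tail is that of independent samples.

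The results for denser graphs need the degrees to be comparable with one another. Nearly regular sequences were counted by McKay and Wormald~\cite{MW1} and by Liebenau and Wormald~\cite{LW}, and ``tame'' dense sequences by Barvinok and Hartigan~\cite{BH}. Isaev and McKay~\cite{IM} obtained expansions of arbitrary precision, also for factors of dense graphs, when the average degree is at least a power of $n$ and the degrees lie within constant factors of each other. For arbitrary graphical sequences, Mehrdad~\cite{Me} estimates $\log g(\bd)$ with error $O(n\log^2n)$. As far as we know, \cite{GW} remains the strongest asymptotic formula for heavy tails, and even the range $\Delta=o(\sqrt M)$ has not been covered. (See~\cite{BR} for directed graphs in nearly that range.)

In any graph, a vertex $i$ has at most $\min\{d_i,k\}$ neighbours in a given $k$-set. So $g(\bd)>0$ implies the Gale--Ryser inequalities $\sum_{i\le k}d_i\le\sum_i\min\{d_i,k\}$. In this paper we determine $g(\bd)$ asymptotically whenever these hold, for $k\le\Delta$, with an extra factor $1-\eps$ on the right. No other restriction is placed on the density or on the spread of the degrees.

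The shape of the formula comes from statistical physics. Its main factor is the Bethe approximation, defined through the cavity equations, which were studied for degree-constrained subgraphs by Salez~\cite{S}. The ratio of the true value to this approximation is the loop series of Chertkov and Chernyak~\cite{CC}. Our determinant is the reciprocal of the edge zeta function of Watanabe and Fukumizu~\cite{WF}, and Mori and Tanaka~\cite{MT} showed that it gives the first correction for large random covers of a fixed graph. See~\cite{Mu,Yi} for related Gaussian approximations to permanents and hafnians.

To prove the formula, we first allow vertices to fall short of their degrees, at a weight $\mu$ for each missing unit. For large $\mu$ the loop series converges. The half-plane theorem of Heilmann and Lieb~\cite{HL} and Wagner~\cite{W} lets us continue the resulting estimate almost to $\mu=0$, in the spirit of Barvinok's interpolation method~\cite{Ba}. This settles all sequences with at least $\log^2M$ entries equal to $1$. A switching argument then reduces every sequence to this case.

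\section{Main results}

We assume that $M$ is even, and asymptotics are for $n\to\infty$. Let $e_s$ be the elementary symmetric function of degree $s$. For an array $\by=(y_{ij})$ of positive numbers, indexed by ordered pairs of distinct vertices, define
\begin{equation}\label{def}
\Psi_{ij}(\by)=\frac{e_{d_i-1}(y_{ki}:k\ne i,j)}{e_{d_i}(y_{ki}:k\ne i,j)},\qquad
B(\by)=\frac{\prod_i e_{d_i}(y_{ki}:k\ne i)}{\prod_{i<j}(1+y_{ij}y_{ji})}.
\end{equation}
Products, roots and logarithms of arrays are taken entrywise, and $\Psi^r$ is the $r$th iterate of $\Psi$. We begin with three special cases of the general result.

\begin{thm}\label{t:sparse}
Suppose that $\tau=o(M)$. Then $\by=\Psi(\by)$ has a unique positive solution $\by^*$, and
\[
g(\bd)=\big(1+O(\tau/M)\big)\sqrt2\,e^{1/4}B(\by^*).
\]
Put $y^{(0)}_{ij}=d_i/\sqrt M$ and $\by^{(m+1)}=\sqrt{\Psi^2(\by^{(m)})\Psi^3(\by^{(m)})}$. Then for each fixed $m\ge0$,
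\[
B(\by^*)=B(\by^{(m)})\exp\big(O(M(\tau/M)^{2m+2})\big).
\]
\end{thm}

\noindent{\bf Remark.} The hypothesis holds throughout the range of~\cite{GW}. It also holds whenever $\Delta=o(\sqrt M)$, since $\tau\le\Delta^2$. If $\tau/M$ is at most a negative power of $M$, a bounded number of iterations suffices, and there are no equations to solve.
\medskip

Following~\cite{GW}, call $\bd$ \emph{power-law distribution-bounded} with parameter $\gamma$ if it has $O(ni^{1-\gamma})$ entries of size at least $i$, uniformly in $i$. This includes the density-bounded sequences, which have $O(ni^{-\gamma})$ entries equal to $i$.

\begin{thm}\label{t:power}
Let $\bd$ be power-law distribution-bounded with fixed parameter $\gamma>2$. Put $a=(\gamma-2)^2/(\gamma-1)^2$, and fix $m$ with $(2m+1)a\ge1$. Then
\[
g(\bd)=\big(1+O(n^{-a})\big)\sqrt2\,e^{1/4}B(\by^{(m)}).
\]
\end{thm}

\noindent{\bf Remark.} The range of $\gamma$ cannot be enlarged, since $\gamma=2$ permits $\Delta\ge n$.

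\begin{thm}\label{t:reg}
Let $d_i=d$ for all $i$, where $1\le d\le(n-1)/2$, and put $\lambda=d/(n-1)$. Then
\[
g(\bd)=\sqrt2\,\big(\lambda^\lambda(1-\lambda)^{1-\lambda}\big)^{\binom n2}\binom{n-1}d^{n}\exp\Big(\frac14-\frac1{4n}+O\Big(\frac1{dn}\Big)\Big).
\]
\end{thm}

\noindent{\bf Remark.} The main term is known from~\cite{MW1,MW2,LW}, and~\cite{IM} gives a full expansion when $d\ge n^\sigma$ for fixed $\sigma>0$. Here a single error term serves for all $d$.
\medskip

For the general result, let $Q=Q(\by)$ be the matrix indexed by ordered pairs of distinct vertices, with
\begin{equation}\label{Qdef}
Q_{ij,ki}=-\frac{\partial\log\Psi_{ij}}{\partial\log y_{ki}}\qquad(k\ne i,j)
\end{equation}
and all other entries zero. It is the transition matrix of a non-backtracking walk on $K_n$.

\begin{thm}\label{t:main}
Fix $0<\eps<1$, and suppose that
\begin{equation}\label{GR}
\sum_{i=1}^kd_i\le(1-\eps)\sum_{i=1}^n\min\{d_i,k\}\qquad\text{for }1\le k\le\Delta .
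\end{equation}
Then, for large $n$, the equation $\by=\Psi(\by)$ has a unique positive solution $\by^*$, and
\[
g(\bd)=\big(1+O(1/M)\big)\frac{2B(\by^*)}{\sqrt{\det\big(I+Q(\by^*)\big)}}.
\]
The implicit constant depends only on $\eps$, and the determinant is $\Theta(1)$.
\end{thm}

\noindent{\bf Remarks.}

\noindent(i) The error has the best possible order. When all degrees are $1$, the ratio of $g(\bd)$ to the main term is $1+1/(12M)+O(M^{-2})$.

\noindent(ii) With $\eps=0$, condition~\eqref{GR} is necessary for $g(\bd)>0$. It is not enough for the theorem: for a star, \eqref{def} is undefined. We make no claim when~\eqref{GR} holds only with $\eps\to0$.

\noindent(iii) By uniqueness, $y^*_{ij}$ depends only on $d_i$ and $d_j$.

\noindent(iv) Degrees of order $M$ are allowed. An example is one vertex of degree about $n/2$, with all other degrees equal to $1$.

\begin{lemma}\label{l:suff}
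Fix $\delta>0$. Each of the following implies~\eqref{GR} for some fixed $\eps>0$ and large $n$.
\begin{enumerate}
\item[(a)] $\tau\le(1/2-\delta)M$.
\item[(b)] There is a symmetric matrix with zero diagonal and row sums $(1+o(1))d_i$, whose other entries lie in $[\delta p,p]$ for some $p\le1-\delta$.
\end{enumerate}
\end{lemma}

Part (b) covers the sequences of~\cite{BH} and, after complementing if necessary, those of~\cite{IM} for the complete graph. We prove Theorem~\ref{t:main} in Section~\ref{s:proof} and Lemma~\ref{l:suff} in Section~\ref{s:simple}. Theorems~\ref{t:sparse}--\ref{t:reg} are derived in Section~\ref{s:app}.

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We take $M$ large. The positive constants $c$ and $C$ may change from line to line. They, and the constants in $O(\cdot)$ and $\asymp$, depend only on $\eps$, and on the parameter $\Lambda$ when it is present. We write $\|\cdot\|$ for the maximum norm and for the induced matrix norm. Zero entries of a degree sequence are discarded, and $\be_j$ is the $j$th unit vector. Put $\pi_i=d_i/M$ and $d(A)=\sum_{i\in A}d_i$.

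We will have to perturb $\bd$ slightly. So call a sequence, of either parity, \emph{admissible} if it satisfies~\eqref{GR} with $M^{3/4}$ added to the right side. All sequences in this section are admissible. Taking $k=\Delta$ gives $\tau\le(1-\eps)M+M^{3/4}$. Call a vertex $i>\Delta$ \emph{light}. Its degree is at most $\min\{\Delta,M/\Delta\}\le\sqrt M$. Hence
\begin{equation}\label{F}
d(A)\le(1-\eps/2)M\qquad\text{whenever }|A|\le(1+\eps/4)\Delta+M^{1/4}.
\end{equation}
In particular $n\ge\Delta+3$, and the light vertices have total degree at least $\eps M/2$.

\subsection{Auxiliary functions}

Define
\[
Z(\bd;\mu)=[x_1^{d_1}\cdots x_n^{d_n}]\;e^{\mu(x_1+\cdots+x_n)}\prod_{i<j}(1+x_ix_j).
\]
This counts graphs with degrees at most $\bd$, where a vertex that falls short by $t$ has weight $\mu^t/t!$. Thus $Z(\bd;0)=g(\bd)$. Throughout, we write
\[
\mu=\nu\sqrt M,\qquad N=(1+|\nu|)\sqrt M,\qquad \omega_{ij}=\min\{1,d_id_j/N^2\}.
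\]
Note that $\sum_j\omega_{ij}\le d_iM/N^2\le d_i$.

Let $E^i_s=[t^s]\,e^{\mu t}\prod_{k\ne i}(1+y_{ki}t)$. Further superscripts denote omitted factors, so that $E^{ij}_s$ omits $k=j$. We extend~\eqref{def} to all $\mu$ by
\[
\Psi_{ij}=E^{ij}_{d_i-1}/E^{ij}_{d_i},\qquad B=\prod_iE^i_{d_i}\Big/\prod_{i<j}(1+y_{ij}y_{ji}),
\]
and we define $Q$ by~\eqref{Qdef}.

Let $\ex_i$ denote expectation over sets $S\subseteq[n]\setminus\{i\}$ with $|S|\le d_i$, where $S$ has probability
\[
\frac1{E^i_{d_i}}\,\frac{\mu^{d_i-|S|}}{(d_i-|S|)!}\prod_{k\in S}y_{ki}.
\]
For complex parameters, $\ex_i$ is just a linear functional. Let $X_{ik}$ indicate that $k\in S$, and put
\[
p_{ik}=\ex_iX_{ik}=\frac{y_{ki}\Psi_{ik}}{1+y_{ki}\Psi_{ik}},\qquad v_{ik}=p_{ik}(1-p_{ik}),\qquad \xi_{ik}=\frac{X_{ik}-p_{ik}}{v_{ik}}.
\]
For a set $J$, let $w_i(J)=\ex_i\prod_{k\in J}\xi_{ik}$, and let $\kappa_i(J)$ be the joint cumulant of the same variables. Differentiating $p_{ij}$ with respect to $\log y_{ki}$ gives
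\begin{equation}\label{Qw}
Q_{ij,ki}=-w_i(\{j,k\})\,v_{ik}.
\end{equation}
At a solution of $\by=\Psi(\by)$ we have $p_{ik}=p_{ki}$, and all partial derivatives of $\log B$ with respect to $\by$ vanish.

For the rest of this subsection, $\by$ is positive and $\nu\ge0$. Let $E_s$ be one of $E^i_s$, $E_s^{ij}$, $E_s^{ijk}$, and let $l$ range over the factors present in it. Then $sE_s=\mu E_{s-1}+\sum_ly_{li}E'_l$, where $E'_l$ is $E_{s-1}$ with the factor $l$ omitted. So for $1\le s\le d_i$,
\begin{equation}\label{E}
\mu+\min_{|S|<s}\sum_{l\notin S}y_{li}\le\frac{sE_s}{E_{s-1}}\le\mu+\sum_ly_{li}.
\end{equation}
We call $\by$ \emph{$\Lambda$-balanced} if $\Lambda^{-1}\le y_{ij}N/d_i\le\Lambda$ for all $i\ne j$. In that case~\eqref{F} and~\eqref{E} give
\begin{equation}\label{Ebal}
E_{s-1}/E_s\asymp s/N\qquad(1\le s\le d_i).
\end{equation}

For distinct $i,j,k$, put $s=d_i$, $x=y_{ki}$, $\vartheta=E^{ijk}_{s-1}/E^{ijk}_s$ and $\rho=E^{ijk}_{s-2}E^{ijk}_s/(E^{ijk}_{s-1})^2$. Newton's inequalities give $0\le\rho\le1-1/s$. Direct calculation gives
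\begin{equation}\label{Qform}
\Psi_{ij}=\vartheta\,\frac{1+x\vartheta\rho}{1+x\vartheta},\qquad
Q_{ij,ki}=\frac{x\vartheta(1-\rho)}{(1+x\vartheta\rho)(1+x\vartheta)}\ge\frac{x\vartheta}{s(1+x\vartheta)^2}>0.
\end{equation}
The function $\Psi_{ij}$ is homogeneous of degree $-1$ in $(\by,\mu)$, and is decreasing in $\mu$ by Newton's inequalities. Hence the row sums of $Q$ are at most $1$, with equality when $\mu=0$.

\subsection{Estimates at a single vertex}

\begin{lemma}\label{l:local}
There is $\delta=\delta(\eps,\Lambda)>0$ with the following property. Let $\by^0$ be $\Lambda$-balanced at $\nu^0\ge0$, and let $(\by,\nu)$ be complex, with $\|\log(\by/\by^0)\|\le\delta$ and $|\nu-\nu^0|\le\delta$.
\begin{enumerate}
\item[(a)] The functions $\log E^i_{d_i}$ and $\log\Psi_{ij}$ are analytic. They differ from their values at $(\by^0,\nu^0)$ by $O(d_i)$ and by at most $1/10$, respectively.
\item[(b)] If $|J|=r\ge2$, then $|w_i(J)|\le C^{r+d_i}$ and $|\kappa_i(J)|\le C^rr!\,d_i^{1-r}$.
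\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=d_i$ and $q_k=ty_{ki}/(1+ty_{ki})$, where $t>0$ is chosen so that $\mu^0t+\sum_kq^0_k=s$. Here a superscript $0$ indicates the value at $(\by^0,\nu^0)$. Clearly $s\le CtN$. At most $(1+\eps/4)s$ indices have $q_k^0>1/(1+\eps/4)$, and the others have $q_k^0(1-q^0_k)\ge cty^0_{ki}$. So by~\eqref{F},
\[
s\ge\sigma^2:=\mu^0t+\sum_kq_k^0(1-q_k^0)\ge ctN .
\]
Thus $t\asymp s/N$ and $\sigma^2\asymp s$. Also $D:=\sum_k|q_k-q^0_k|+|\mu-\mu^0|t=O(\delta s)$. Put
\[
P(z)=e^{\mu t(z-1)}\prod_k\big(1+q_k(z-1)\big),\qquad \phi_k(z)=\frac{z-1}{1+q_k(z-1)},\qquad \hat\xi_k=\frac{X_{ik}-q_k}{q_k(1-q_k)}.
\]
Let $P_j$ denote $P$ with $q_j$ replaced by $0$. Then
\[
E^i_s=t^{-s}e^{\mu t}\prod_k(1+ty_{ki})\,[z^s]P,\qquad
\frac{\Psi_{ij}}t=\frac{[z^s]zP_j}{[z^s]P_j},\qquad
\ex_i\prod_{k\in J}\hat\xi_k=\frac{[z^s]P\prod_{k\in J}\phi_k}{[z^s]P}.
\]
On the unit circle, $|P\prod_J\phi_k|\le2^re^{Cs}$.

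Suppose first that $s\ge s_0$, a large constant. With $z=e^{\mathrm i\theta}$, a small constant $\theta_0$, and $u\in\mathbb C^J$, define
\[
F(u)=\frac1{2\pi}\int_{|\theta|\le\theta_0}z^{-s}P\exp\Big(\sum_{k\in J}u_k\phi_k\Big)d\theta+\frac1{2\pi}\int_{\theta_0<|\theta|\le\pi}z^{-s}P\prod_{k\in J}(1+u_k\phi_k)\,d\theta .
\]
The multilinear Taylor coefficients of $F(u)/F(0)$ are the joint moments of the $\hat\xi_k$. So their joint cumulant is $(\prod_{k\in J}\partial/\partial u_k)\log F$ at $u=0$.

Assume that $D+\|u\|_1\le\delta_1s$, where $\delta_1$ is small compared with $\theta_0^2$. The second integrand is $z^{-s}P$ with $q_k+u_k$ in place of $q_k$. We have $|1+q(z-1)|\le\exp(-q(1-q)(1-\cos\theta))$ for $0\le q\le1$, and this bound is at least $1/2$. Hence the second integrand has modulus at most $\exp(-c\theta_0^2s+C\delta_1s)$.

The first integrand is $e^{sh(\theta)}$, where $h$ is analytic for complex $|\theta|\le1/4$. There $h$ differs by $O(\delta_1)$ from the unperturbed function, which is $-\sigma^2\theta^2/2s+O(\theta^3)$. So $h$ has a saddle point $\theta_*=O(\delta_1)$, with $h(\theta_*)=O(\delta_1)$ and $h''(\theta_*)=-\sigma^2/s+O(\delta_1)$. Move the contour to the horizontal line through $\theta_*$. The vertical pieces at $\pm\theta_0$ satisfy the same bound as the second integral, and Laplace's method gives
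\[
F(u)=\big(1+O(s^{-1/2})\big)\frac{e^{sh(\theta_*)}}{\sqrt{-2\pi sh''(\theta_*)}}.
\]
Thus $\log F$ is analytic and $O(s)$. Cauchy's estimate on the polydisc of radius $\delta_1s/2r$ bounds the cumulant by $Cs(2r/\delta_1s)^r\le C^rr!\,s^{1-r}$. The same calculation applies to $P_j$ and $zP_j$, and shows that $\Psi_{ij}/t=1+O(\delta_1+s^{-1/2})$. This proves (a), and it proves (b) with $\hat\xi_k$ in place of $\xi_{ik}$.

Now suppose $s<s_0$. By~\eqref{Ebal}, the coefficients $[z^s]P^0$, $[z^s]P_j^0$ and $[z^{s-1}]P_j^0$ are $\Theta(1)$. They change by $O(\delta)$, so (a) holds for small $\delta$. The moments of order $r$ are at most $C^r$, so the cumulants are at most $C^rr!$.

Finally, $|\Psi_{ik}|\asymp t$, and $\Psi_{ik}$ has small argument. Hence $\xi_{ik}=a_k\hat\xi_k+b_k$ with $a_k,b_k=O(1)$, and (b) follows.
\end{proof}

In the setting of the lemma, $|p_{ik}|$ and $|v_{ik}|$ are $O(\omega_{ik})$. So~\eqref{Qw} gives
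\begin{equation}\label{Qup}
|Q_{ij,ki}|\le C\omega_{ik}/d_i\le Cd_k/N^2,\qquad |(Q^2)_{ab,jl}|\le C\omega_{jl}/M .
\end{equation}
The second bound implies that, for every matrix $A$,
\begin{equation}\label{trace}
|\tr(AQ^2)|\le C\|A\|.
\end{equation}
For balanced $\by$ we have $v_{ik}\asymp x\vartheta/(1+x\vartheta)^2$ in the notation of~\eqref{Qform}. Comparing~\eqref{Qw} with~\eqref{Qform} then shows that $1-\rho=O(1/d_i)$. Therefore
\begin{equation}\label{omit}
\vartheta(1-C\pi_k)\le\Psi_{ij}\le\vartheta .
\end{equation}

\subsection{Solving the equations}

For positive $\by$ and $\by'$ we have $\log\Psi(\by')-\log\Psi(\by)=-\bar Q\log(\by'/\by)$, where $\bar Q$ is the average of $Q$ over the segment from $\log\by$ to $\log\by'$.

\begin{lemma}\label{l:inv}
Let $\nu\ge0$, and let $\bar Q$ be an average of matrices $Q(\by)$ over positive arrays. Then $I+\bar Q$ is invertible. If the arrays are $\Lambda$-balanced, then $\|(I+\lambda\bar Q)^{-1}\|=O(1)$ for $0\le\lambda\le1$.
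\end{lemma}

\begin{proof}
We use the identity $(I+\bar Q)(I-\bar Q+\bar Q^2/2)=I-(\bar Q^2-\bar Q^3)/2$. For distinct light $k,l\notin\{i,j\}$, both $\bar Q^2$ and $\bar Q^3$ have a positive $(ij,lk)$ entry. Hence $\|\bar Q^2-\bar Q^3\|<2$, which proves the first claim.

In the balanced case, \eqref{Qform} gives $\bar Q_{ij,ki}\ge cd_k/N^2$ for light $k$, because $d_id_k\le M$. If $\nu$ is bounded, the two entries above are therefore at least $c\pi_k\pi_l$, and so $\|\bar Q^2-\bar Q^3\|\le2-c$. The same argument applies to $\lambda\bar Q$ when $\lambda\ge1/2$. If $\lambda<1/2$, or $\nu$ is large, then $\|\lambda\bar Q\|\le1/2$.
\end{proof}

The next lemma plays the part that~\cite[Lemma 4.1]{CDS} plays for dense sequences.

\begin{lemma}\label{l:sol}
For each $\nu\ge0$, the equation $\by=\Psi(\by)$ has a unique positive solution, and this solution is $\Lambda_0$-balanced, where $\Lambda_0=\Lambda_0(\eps)$.
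\end{lemma}

\begin{proof}
Uniqueness follows from Lemma~\ref{l:inv}. For $\nu>0$, \eqref{E} shows that $\Psi$ preserves the box $d_i/(\mu+M/\mu)\le y_{ij}\le d_i/\mu$. So a solution exists by Brouwer's theorem. It is continuous in $\nu$ by uniqueness, and it is $2$-balanced for $\nu\ge1$.

Put $\eta=\eps^2/100$. Fix $\Lambda$ so large that $[1,\eps\Lambda/20]$ contains at least $1/\eta$ disjoint intervals of the form $(\eta^5\zeta,\zeta]$. We show that $\max y_{ij}\sqrt M/d_i<\Lambda$ for all $\nu\in(0,1]$. The lower bound on $\by$ then follows from~\eqref{E}, and the case $\nu=0$ follows by taking a limit.

Suppose not. By continuity, the maximum equals $\Lambda$ for some $\nu\in(0,1]$. By~\eqref{E}, $\by$ is then $O(\Lambda)$-balanced. Call a vertex \emph{giant} if its degree exceeds $M^{0.9}$. There are at most $M^{0.1}$ of these. Define $z_i=\min_jy_{ij}\sqrt M/d_i$. Since $\vartheta$ is symmetric in $j$ and $k$, \eqref{omit} gives, for large $M$,
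\begin{equation}\label{z}
z_i\le y_{ik}\sqrt M/d_i\le2z_i\qquad\text{if $k$ is not giant.}
\end{equation}
The lower bound holds for all $k$.

\emph{Finding a gap.} Take $y_{ij}=\Lambda d_i/\sqrt M$. By~\eqref{E} and~\eqref{F}, some non-giant $k$ has $y_{ki}\le2d_k/(\eps\Lambda\sqrt M)$. Applying~\eqref{E} at $k$, together with~\eqref{z}, gives $\sum_l\pi_lz_l\ge\eps\Lambda/5$. As $z_l\le\Lambda$, the vertices with $z_l\ge\eps\Lambda/10$ have total degree at least $\eps M/10$. By the choice of $\Lambda$, there is $\zeta\ge\eta^{-5}$ such that the sets $A=\{l:z_l>\zeta\}$ and $A'=\{l:z_l>\eta^5\zeta\}$ satisfy
\[
d(A)\ge\eps M/10,\qquad d(A'\setminus A)\le\eta M .
\]
List $A$ in increasing order of degree. Let $A^-$ be the shortest initial segment with $d(A^-)\ge\eta M$, and let $d_*$ be the degree of its last vertex. Let $A^+$ consist of that vertex and all later ones, and put $k=|A^+|$. Then $d(A^+)\ge d(A')-2\eta M$.

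\emph{Bounding $k$.} Applying~\eqref{E} at a vertex of $A$ shows that deleting the last $\Delta+1$ vertices of $A$ leaves total degree at most $M/\zeta^2$. If $k>\Delta$, what remains has total degree at least $\eta M-d_*\ge\eta M-\sqrt M$, which is impossible. So $k\le\Delta$. Next, if $d_*\le M^{0.2}$, then $p_{il}\ge\zeta^2d_id_l/2M$ for distinct $i,l\in A^-$. This contradicts $\sum_lp_{il}\le d_i$. So $k\le M/d_*\le M^{0.8}$.

\emph{Contradicting admissibility.} Let $i$ be a non-giant vertex, and let $S$ be the random set of $\ex_i$. Put $D=d_i-|S\cap A'|$ and $U=A\setminus(S\cup\{i\})$. We claim that
\begin{equation}\label{gap}
\ex_i\big(D\,d(U)\big)\le3\eta^5d_iM .
\end{equation}
For $l\in S\setminus A'$ and $l'\in U$, replacing $l$ by $l'$ gives a set $S'$ with $d_{l'}\pr(S)\le2\eta^5d_l\pr(S')$, by~\eqref{z}. Adding $l'\in U$ to $S$ gives a set $S'$ with $(d_i-|S|)d_{l'}\pr(S)\le(\nu M/\zeta)\pr(S')$. Each $S'$ contains at most $d_i$ choices of $l'$, so summing these inequalities proves~\eqref{gap}.

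If $d(U)\le\eta^3M$, then $S\cup\{i\}$ contains at least half of the total degree of $A^-$, and so $d_i+1\ge\eta M/2d_*$. In this case $|A^+\cap U|\le\eta^3M/d_*\le4\eta^2d_i$. The other case contributes at most $3\eta^2d_i$ to $\ex_iD$, by~\eqref{gap}. Hence
\[
\sum_{l\in A'}p_{il}=\ex_i|S\cap A'|\ge\min\{d_i,k\}-7\eta^2d_i-\mathbf 1[i\in A^+].
\]
Sum this over the non-giant $i$, using $p_{il}=p_{li}$. With $\Sigma=\sum_i\min\{d_i,k\}$, we obtain $d(A')\ge\Sigma-7\eta^2M-2M^{0.9}$, and so $d(A^+)\ge\Sigma-3\eta M$. But admissibility gives $d(A^+)\le(1-\eps)\Sigma+M^{3/4}$. This implies both $\eps\Sigma\le4\eta M$ and $\Sigma\ge\eps M/20$, contrary to the choice of $\eta$.
\end{proof}

By Lemma~\ref{l:local}(a), the map $\log(\by/\Psi(\by))$ is analytic and bounded on a complex ball of fixed radius about each of these solutions. Its derivative $I+Q$ has bounded inverse. The implicit function theorem therefore extends the solution analytically to
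\[
\Omega=\{\nu\in\mathbb C:\operatorname{dist}(\nu,[0,\infty))<\delta\}
\]
for some $\delta=\delta(\eps)>0$. The local extensions agree, since they agree for $\nu\ge0$. Taking $\delta$ small, we may assume that Lemma~\ref{l:local} applies throughout $\Omega$ and, by Cauchy's estimate for $Q$, that $\|(I+\lambda Q)^{-1}\|=O(1)$ for $0\le\lambda\le1$.

From now on, $B$ and $Q$ are evaluated at this solution unless stated otherwise. As $\tr Q=0$, \eqref{trace} gives
\begin{equation}\label{det}
\log\det(I+Q)=-\int_0^1\lambda\tr\big((I+\lambda Q)^{-1}Q^2\big)\,d\lambda=O(1).
\end{equation}

\subsection{The loop expansion}

At the solution,
\[
1+v_{ij}\xi_{ij}\xi_{ji}=\mathbf 1[X_{ij}=X_{ji}]\,(1+y_{ij}y_{ji})(y_{ij}y_{ji})^{-X_{ij}}.
\]
Taking the $\ex_i$ independently, we obtain the loop series of~\cite{CC}:
\begin{equation}\label{loop}
Z/B=\ex\prod_{i<j}(1+v_{ij}\xi_{ij}\xi_{ji}).
\end{equation}
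We next separate out the contribution of cycles. Take a variable $u_h$ for each ordered pair $h=ik$. For a symmetric matrix $G$, put
\[
\langle F\rangle_G=\exp\Big(\frac12\sum_{h,h'}G_{h,h'}\partial_h\partial_{h'}\Big)F\Big|_{u=0}.
\]
Let $f_i=\sum_Jw_i(J)\prod_{k\in J}u_{ik}$. Let $V$ have entries $V_{ij,ji}=v_{ij}$, and let $W_i$ have entries $(W_i)_{ij,ik}=w_i(\{j,k\})$ for $j\ne k$, all other entries being zero. Put $W=\sum_iW_i$. Then~\eqref{loop} says that $Z/B=\langle\prod_if_i\rangle_V$, and~\eqref{Qw} says that $WV=-Q$. Completing the square in Wick's formula gives, as formal power series in $\lambda$,
\begin{equation}\label{wick}
\Big\langle\prod_if_i\Big\rangle_{\lambda V}=\det(I+\lambda Q)^{-1/2}\Big\langle\prod_if_ie^{-u^TW_iu/2}\Big\rangle_{G},\qquad G=\lambda V(I+\lambda Q)^{-1}.
\end{equation}
The last bracket equals $\sum_{m\ge0}\Theta_m$, where $\Theta_0=1$ and
\begin{equation}\label{Theta}
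\Theta_m=\frac1{2^mm!}\sum_{h_1,\ldots,h_{2m}}\ \prod_{s=1}^mG_{h_{2s-1},h_{2s}}\prod_ic_i .
\end{equation}
Here we call the positions $1,\ldots,2m$ \emph{legs}, and we call the pairs $(2s-1,2s)$ \emph{links}. A leg with \emph{label} $h=ik$ is \emph{at} the vertex $i$. The number $c_i$ is the derivative of $f_ie^{-u^TW_iu/2}$ at $0$ with respect to the variables of all legs at $i$. A leg is \emph{repeated} if another leg has the same label.

\begin{lemma}\label{l:c}
Suppose that there are $r\ge1$ legs at $i$, of which $b$ are repeated. Then $c_i=0$ if $r\le2$, and in general
\[
|c_i|\le C^r(r/d_i)^{r/2},\qquad |c_i|\le C^r(r/d_i)^\beta,\quad\text{where }\beta=\max\{r/2,(2r-b)/3\}.
\]
For fixed $r$, we have $c_i=O(d_i^{q-r})$, where $q=\lfloor r/2\rfloor$ in general and $q=\lfloor r/3\rfloor$ if $b=0$.
\end{lemma}

\begin{proof}
The case $r\le2$ is immediate from the definition of $W_i$. By Leibniz's rule, $c_i$ is a sum over sets $J$ of legs with distinct labels, and over pairings of the other legs. Each term is $w_i(J)$ times a product of entries of $-W_i$, and these entries are $O(1/d_i)$. If $r>d_i$, Lemma~\ref{l:local}(b) thus gives $|c_i|\le C^r(r/d_i)^{r/2}$. The other bounds follow in this case, since $r/d_i>1$.

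If $r\le d_i$, expand $w_i(J)$ in cumulants. Each term now corresponds to a partition of the legs into blocks of size at least $2$, and each partition gives at most $2^r$ terms. Suppose that a partition has a block consisting of two unrepeated legs. Moving this block into or out of $J$ changes the sign of a term, so the terms of this partition cancel. Every remaining partition has $q\le\min\{r/2,(r+b)/3\}$ blocks. Over all partitions into $q$ blocks, the products of the factorials of the block sizes sum to $\binom{r-1}{q-1}r!/q!\le2^rr^{r-q}$. By Lemma~\ref{l:local}(b), these partitions contribute at most $C^r(r/d_i)^{r-q}$. All the bounds follow.
\end{proof}

\begin{lemma}\label{l:Theta}
Let $\lambda=1$ and $\nu\in\Omega$. Then
\begin{enumerate}
\item[(a)] $|\Theta_m|\le\big(C/(1+|\nu|)^2\big)^m$ for all $m$;
\item[(b)] $|\Theta_m|\le(Cm/M)^{m/32}$ for $1\le m\le M/5$;
\item[(c)] $\Theta_m=O(1/M)$ for each fixed $m\ge1$.
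\end{enumerate}
For large $|\nu|$, part (a) holds for all complex $\lambda$ with $|\lambda|\le1$.
\end{lemma}

\begin{proof}
We have $G=V-VQ+V(I+Q)^{-1}Q^2$. So by~\eqref{Qup}, the entries of $G$ are bounded by a constant times those of the symmetric matrix
\[
\Gamma_{ik,jl}=\omega_{ik}\mathbf 1[k=j,\,l=i]+\frac{\omega_{ik}\omega_{jk}}{d_k}\mathbf 1[k=l,\,i\ne j]+\frac{\omega_{ik}\omega_{jl}}M .
\]
For large $|\nu|$ we have $\|Q\|\le1/2$, so the same holds whenever $|\lambda|\le1$. Note that
\begin{equation}\label{Gam}
\sum_l\Gamma_{ik,jl}\le\omega_{ik}\big(\mathbf 1[k=j]+2\pi_j\big),\qquad \sum_{k,l}\Gamma_{ik,jl}\le\frac{3d_id_j}{N^2},\qquad \sum_k\Gamma_{ik,ik}\le\pi_i .
\end{equation}

For a term of~\eqref{Theta}, let $r_i$ be the number of legs at $i$, and put
\[
\Pi=\prod_s\Gamma_{h_{2s-1},h_{2s}},\qquad L=\prod_i\Big(\frac{r_i}{m\pi_i}\Big)^{r_i}.
\]
Since $\sum r_i=2m$, convexity gives $L\ge1$. All sums below are restricted to terms with no $r_i\in\{1,2\}$. We have $(2m)!\prod_i\pi_i^{r_i}/r_i!\le(2e)^{2m}/L$. So the middle bound in~\eqref{Gam} gives
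\begin{equation}\label{L}
\sum\Pi L^{2/3}\le\Big(\frac{CM^2}{N^2}\Big)^m\prod_i\Big(1+\sum_{r\ge3}(m\pi_i/r)^{r/3}\Big)\le\Big(\frac{CM}{(1+|\nu|)^2}\Big)^m .
\end{equation}
In the last step we used $\sum_{r\ge3}(x/r)^{r/3}\le6(e^x-1)\le e^{6x}-1$. This holds because $(x/r)^{r/3}\le x^k/k!+x^{k+1}/(k+1)!$ for $k=\lfloor r/3\rfloor$. By Lemma~\ref{l:c},
\begin{equation}\label{crude}
\prod_i|c_i|\le C^m(m/M)^mL^{1/2},
\end{equation}
and (a) follows from~\eqref{L}.

For (b), first consider the terms with at most $m/2$ repeated legs. Their exponents $\beta_i$ in Lemma~\ref{l:c} satisfy $\beta_i\le2r_i/3$ and $\sum\beta_i\ge7m/6$. Since $(x/r)^{ar}\le e^{x}$ for $0\le a\le1$, we get $\prod|c_i|\le C^m(m/M)^{7m/6}L^{2/3}$. By~\eqref{L}, these terms contribute at most $C^m(m/M)^{m/6}$.

In each of the other terms, at least $m/8$ links contain a leg whose label occurred at an earlier leg. Given the earlier links, \eqref{Gam} bounds the total $\Gamma$-weight of the choices for such a link by $12m+1$, and that for an arbitrary link by $3M$. So over these terms, $\sum\Pi\le(CM)^m(m/M)^{m/8}$. H\"older's inequality and~\eqref{L} give
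\[
\sum\Pi L^{1/2}\le\Big(\sum\Pi L^{2/3}\Big)^{3/4}\Big(\sum\Pi\Big)^{1/4}\le(CM)^m(m/M)^{m/32}.
\]
With~\eqref{crude}, this proves (b).

For (c), fix the partition of the legs according to their vertices. Let the classes have sizes $r_a\ge3$, and let $q_a\ge1$ be as in Lemma~\ref{l:c}. Summing first over the second coordinates of the labels, we bound the contribution by a constant times
\[
M^{-m}\prod_a\sum_id_i^{q_a}\le M^{-m+\sum q_a}.
\]
This is $O(1/M)$ if some $r_a$ is odd, or if no leg is repeated. Otherwise we may take $q_a=r_a/2\ge2$ for all $a$, and fix two legs with the same label $ik$.

If these two legs form a link, the last bound in~\eqref{Gam} improves our estimate by a factor $1/d_i$. If not, suppose that their links lead to vertices $j$ and $j'$. By~\eqref{Gam}, the total weight of the two links is at most
\[
\sum_k\omega_{ik}^2\big(\mathbf 1[k=j]+2\pi_j\big)\big(\mathbf 1[k=j']+2\pi_{j'}\big)\le d_i\pi_j\mathbf 1[j=j'\ne i]+8d_i\pi_j\pi_{j'},
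\]
in place of $O(d_i^2\pi_j\pi_{j'})$. So the estimate improves either by $1/d_i$, or by $M/d_id_j$ with $j\ne i$. The former lowers one exponent $q_a$ by $1$. The latter lowers two different exponents by $1$ and multiplies by $M$. All exponents remain positive, so in every case the contribution is $O(1/M)$.
\end{proof}

Choose a small constant $c_0>0$ and define, with $\lambda=1$,
\[
Y(\bd;\mu)=B\det(I+Q)^{-1/2}\sum_{m\le c_0M}\Theta_m,\qquad \tg(\bd)=Y(\bd;0).
\]
Our aim is to show that $g(\bd)$ is very close to $2\tg(\bd)$.

\begin{cor}\label{c:Y}
The function $Y$ is analytic for $\nu\in\Omega$ and positive for $\nu\ge0$. There is a constant $\nu_0\ge1$ such that, in $\Omega$ (after reducing $\delta$),
\begin{enumerate}
\item[(a)] $Y=(1+O(1/M))B\det(I+Q)^{-1/2}$;
\item[(b)] $Z=(1+O(e^{-cM}))Y$ if $\re\nu\ge\nu_0$;
\item[(c)] $\partial_\mu\log Y=O(\sqrt M)$ and $\partial^2_\mu\log Y=O(1)$, and $\chi:=\partial_\mu\log Y|_{\mu=0}\asymp\sqrt M$.
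\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from Lemma~\ref{l:Theta}, using (c) for $m<32$ and (b) for larger $m$. If $\nu_0$ is large, then $|\Theta_m|\le e^{-m}$ for $\re\nu\ge\nu_0$ and $|\lambda|\le1$. Both sides of~\eqref{wick} are then analytic for $|\lambda|<1$ and continuous on the closed disc. So they agree at $\lambda=1$, which gives (b).

Since $B$ is stationary in $\by$, we have $\partial_\mu\log B=\sum_iE^i_{d_i-1}/E^i_{d_i}$. This is $O(\sqrt M)$ by Lemma~\ref{l:local}(a) and Cauchy's estimate, and is $\Theta(\sqrt M)$ at $\mu=0$ by~\eqref{Ebal}. Also $\log(Y/B)=O(1)$ by~\eqref{det}. Cauchy's estimate now gives (c).
\end{proof}

\subsection{Comparing nearby sequences}

\begin{lemma}\label{l:ratio}
If $\bd$ and $\bd-\be_j$ are admissible and $0\le\nu\le\nu_0+2$, then $Y(\bd-\be_j;\mu)/Y(\bd;\mu)\asymp d_j/\sqrt M$.
\end{lemma}

\begin{proof}
By~\eqref{det} and Corollary~\ref{c:Y}(a), it suffices to prove this for $B$. Let primes refer to $\bd-\be_j$, and let $\by$ and $\by'$ be the two solutions. If $d_j=1$, we omit the entries of $\by$ that involve $j$ when substituting into $\Psi'$ and $B'$. Then $x=\log(\by'/\by)$ satisfies $(I+\bar Q)x=b$, where $b=\log(\Psi'(\by)/\Psi(\by))$ and $\bar Q$ is an average over balanced arrays.

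If $d_j=1$, then $\|b\|=O(1/M)$ by~\eqref{omit}. If $d_j\ge2$, the only nonzero entries of $b$ are the $b_{jk}$. These are $O(1)$ by~\eqref{Ebal}, and they satisfy $\partial_\mu\log\Psi_{jk}=(e^{b_{jk}}-1)\Psi_{jk}$. The left side of this equation is $O(M^{-1/2})$ by Lemma~\ref{l:local}(a), so $b_{jk}=O(1/d_j)$.

In both cases $\|\bar Qb\|=O(1/M)$ by~\eqref{Qup}. By Lemma~\ref{l:inv}, $\|x-b\|=O(1/M)$, and so $\sum\omega_{ik}|x_{ik}|=O(1)$. At balanced arrays, $\partial\log B'/\partial\log y_{ik}=O(\omega_{ik})$. Hence $B'(\by')\asymp B'(\by)$.

Finally, $B'(\by)/B(\by)=E^j_{d_j-1}/E^j_{d_j}\asymp d_j/\sqrt M$. When $d_j=1$, this equality uses $E^i_{d_i}=(1+y_{ij}y_{ji})E^{ij}_{d_i}$.
\end{proof}

From here on, $\bd^*$ is the sequence in Theorem~\ref{t:main}, $M$ is its sum, and $T=\lceil\log^2M\rceil$. A \emph{leaf} is an entry equal to $1$, and $\bd^+$ denotes $\bd$ with a new leaf appended. A \emph{move} lowers an entry by $1$ or appends a leaf. A sequence is \emph{near} if it can be reached from $\bd^*$ in at most $M^{0.6}$ moves. Moves do not increase $\Delta$, so near sequences are admissible.

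We will use the two-constants theorem~\cite{R}: if an analytic function satisfies $|f|\le K$ on a domain, and $|f|\le k\le K$ on a part of the boundary that has harmonic measure $h$ from the point $\nu$, then $|f(\nu)|\le k^hK^{1-h}$. It shows that $\tg$ inherits the linear recurrences satisfied by $Z$.

\begin{lemma}\label{l:transfer}
Suppose that $\sum_aP_a(\mu)\,\partial_\mu^{k_a}Z(\bd^a;\mu)=0$ identically. Suppose also that each $\bd^a$ is near, that $k_a\le T$, and that the $P_a$ are polynomials with $\sum_a|P_a(\mu)|\le\exp(M^{0.7})$ for $|\mu|\le M$. Then for every near $\bd$,
\[
\sum_aP_a(0)\,\partial_\mu^{k_a}Y(\bd^a;0)=O(e^{-cM})\,\tg(\bd).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:ratio}, $\log(Y(\bd^a;\mu)/Y(\bd;\mu))=O(M^{0.7})$ for $\nu\in[0,\nu_0+2]$. By Corollary~\ref{c:Y}(c), it is $O(M)$ in a fixed complex neighbourhood of this segment. Apply the two-constants theorem in that neighbourhood, slit along the segment. It follows that the logarithm is $O(M^{0.9})$ within some fixed distance $3\delta'$ of the segment.

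Now consider $\sum_aP_a(\mu)\partial_\mu^{k_a}Y(\bd^a;\mu)/Y(\bd;\mu)$ on the rectangle $-\delta'\le\re\nu\le\nu_0+1$, $|\im\nu|\le\delta'$. By Cauchy's estimate on discs of radius $1$ in $\mu$, it is at most $\exp(O(M^{0.9}))$ in modulus. On the right-hand side of the rectangle it is $O(e^{-cM})$, by Corollary~\ref{c:Y}(b) and the identity for $Z$. A second use of the two-constants theorem gives the result at $\nu=0$.
\end{proof}

\subsection{Sequences with many leaves}

We need the following form of the half-plane theorem~\cite{HL,W}, and recall its proof.

\begin{lemma}\label{l:zeros}
All zeros of $Z(\bd;\mu)$ lie on the imaginary axis.
\end{lemma}

\begin{proof}
The polynomial $\prod_i(1+\mu x_i/k)^k\prod_{i<j}(1+x_ix_j)$ is nonzero when all its variables have positive real part. By the Gauss--Lucas and Hurwitz theorems, this property is preserved by differentiating in $x_i$, by setting $x_i=0$, and by letting $k\to\infty$, unless the result vanishes identically. So $Z\ne0$ for $\re\mu>0$. Finally, $Z(\bd;-\mu)=\pm Z(\bd;\mu)$.
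\end{proof}

\begin{lemma}\label{l:leaves}
Let $\bd$ have even sum and be reachable from $\bd^*$ in at most $M^{0.55}$ moves. Then $g(\bd)=O(e^T)\tg(\bd)$. If $\bd$ has at least $T$ leaves, then $g(\bd)=(2+O(e^{-cT}))\tg(\bd)$.
\end{lemma}

\begin{proof}
First take any near sequence, and consider $f=\log(Z/Y)$ on the rectangle $1/M\le\re\nu\le\nu_0$, $|\im\nu|\le\delta/2$. By Lemma~\ref{l:zeros} and Corollary~\ref{c:Y}(c), $f$ is analytic and $df/d\nu=O(M/\re\nu)$. On the right-hand side, $f=O(e^{-cM})$. Hence $f=O(M^2)$ throughout.

If $|\im\nu|\le\delta/4$, the harmonic measure of the right-hand side is at least $c(\re\nu-1/M)$, by comparison with $\sinh(\pi(\re\nu-1/M)/\delta)\cos(\pi\im\nu/\delta)$. Write $\mu=z/\chi$, so that $\nu$ is a multiple of $z$ by a positive factor of order $1/M$. The two-constants theorem gives
\begin{equation}\label{arc}
Z=(1+O(e^{-cT}))Y\qquad\text{for }|z|=T,\ |\arg z|\le\pi/3 .
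\end{equation}
Moreover, by Corollary~\ref{c:Y}(c),
\begin{equation}\label{Yexp}
Y=(1+O(T^2/M))\,e^z\,Y(0)\qquad\text{for }|z|=T.
\end{equation}
Since $Z$ has nonnegative coefficients, $Z(0)\le Z(T/\chi)$. This proves the first claim.

Now delete $T$ leaves from $\bd$ to obtain $\bd^\circ$, and let $Z$, $Y$ and $\chi$ refer to $\bd^\circ$. Let $k\le T$ with $k\equiv T\pmod2$. We compute $Z^{(k)}(0)$ and $Y^{(k)}(0)$ by Cauchy's formula on $|z|=T$. As $Z(-\mu)=(-1)^TZ(\mu)$, the integral for $Z$ is twice the integral over the right half of the circle. By Lemma~\ref{l:zeros}, $|Z|$ does not increase as $|\arg z|$ goes from $0$ to $\pi/2$. So off the arc in~\eqref{arc}, both $Z$ on the right half and $Y$ on the whole circle are $O(e^{T/2}Y(0))$. Using $k!\,T^{-k}e^T\le3T^{T-k+1/2}$, we obtain
\[
Z^{(k)}(0)-2Y^{(k)}(0)=O(e^{-cT}T^{T-k})\chi^kY(0),\qquad Y^{(k)}(0)=\big(1+O(T^{T-k+3}/M)\big)\chi^kY(0).
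\]

Classify graphs by the number $k$ of the $T$ deleted leaves that are joined to vertices of $\bd^\circ$. This gives
\[
Z(\bd;\mu)=\sum_{k=0}^T\binom TkH_{T-k}(\mu)\,Z^{(k)}(\mu),
\]
where $H_l$ is the polynomial $Z$ for a sequence of $l$ leaves. At $\mu=0$, the coefficient of $Z^{(k)}$ vanishes unless $k\equiv T\pmod 2$, and is at most $T^{T-k}$. By Lemma~\ref{l:transfer}, the same identity holds for $Y$ at $\mu=0$, up to a negligible error. Since $T^2=o(\chi)$, we conclude that $\tg(\bd)\sim\chi^TY(0)$ and $g(\bd)-2\tg(\bd)=O(e^{-cT})\chi^TY(0)$.
\end{proof}

\subsection{Switchings that create a leaf}

\begin{lemma}\label{l:switch}
Let $\bd$ have even sum and fewer than $T$ leaves, and be reachable from $\bd^*$ in at most $M^{0.55}$ moves. Then there is a random sequence $\bd'$ with even sum, obtained from $\bd$ by $O(T\sqrt M)$ moves, such that
\[
\frac{g(\bd)}{\tg(\bd)}=\big(1+O(e^{-cM})\big)\,\ex\frac{g(\bd')}{\tg(\bd')}.
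\]
The probability that $\bd'$ has more leaves than $\bd$ is at least $c/T$, and the probability that it has fewer is at most $M^{-1/3}$.
\end{lemma}

\begin{proof}
There are at least $c\sqrt M$ light vertices. Choose a set $R$ of $T+1$ light vertices, none of them a leaf, and fix $a\in R$. A \emph{frame} for $\bd$ is a graph $F$ whose edges all meet $R$, with degree $d_i$ at each $i\in R$ and at most $d_i$ at each other vertex. Put $\bd^F=\bd-\deg_F$. Clearly $g(\bd)=\sum_Fg(\bd^F)$ and $g(\bd^+)=\sum_jg(\bd-\be_j)$, where $j$ ranges over the positive entries.

Both identities extend to $Z(\,\cdot\,;\mu)$, with extra terms, divisible by $\mu$, in which the deleted vertices fall short of their degrees. By Lemma~\ref{l:transfer}, they hold for $\tg$ with relative error $O(e^{-cM})$. This applies to all the sequences below, and to subsets of $R$.

Let $\mathcal F$ and $\mathcal F'$ be the sets of frames for $\bd$ and for $\bd-\be_a$. For $F\in\mathcal F'$, let $\bd^F$ mean $\bd-\be_a-\deg_F$. In each set, choose $F$ at random with probability proportional to $\tg(\bd^F)$.

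\emph{Edge probabilities.} Let $b\in R$. Up to a factor $1+o(1)$, the probability that $b$ has neighbourhood $S$ is proportional to the value of $\tg$ after deleting $b$ and its edges. By Lemma~\ref{l:ratio}, exchanging $l\in S$ for $l'\notin S\cup\{b\}$ multiplies this by $\Theta(d_{l'}/d_l)$. By~\eqref{F}, the possible $l'$ have total degree at least $cM$. The exchange can be reversed in at most $d_b$ ways. Hence, in both $\mathcal F$ and $\mathcal F'$,
\begin{equation}\label{edge}
\pr(bl\in F)=O(d_bd_l/M).
\end{equation}

\emph{Flexible frames.} Let $S_b=N_F(b)\setminus R$ and $s_b=|S_b|$. Call $F\in\mathcal F'$ \emph{flexible} if for each $j\notin R$ there is $b\in R\setminus\{a\}$ such that
\begin{equation}\label{flex}
j\notin S_b\qquad\text{and}\qquad|S_b\setminus N_F(a)|\ge c_1s_b>0,
\end{equation}
where $c_1$ is a small constant. We show that $F$ is flexible with probability $1-o(1)$.

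If $d_b>T$, then $s_b\ge1$. Otherwise, by~\eqref{edge}, $b$ has a neighbour in $R$ with probability $O(T^2M^{-1/2})$. So with probability $1-o(1)$, the edges inside $R$ are such that $s_b\ge1$ for all $b$.

Fix $j$ and $b$, and condition on all edges of $F$ except those from $b$ to $S_b$, assuming $s_b\ge1$. Let $\bd^\circ$ be the sequence of degrees outside $R$ left unused by these edges. An exchange of $l$ for $l'$ in $S_b$ now multiplies the probability by $\Theta(d^\circ_{l'}/d^\circ_l)$. As before, $\pr(j\in S_b)\le C(s_bd_j/M)\pr(j\notin S_b)$. Since $b$ is light, $s_bd_j=O(M)$, and so $\pr(j\notin S_b)\ge c$.

Condition also on $j\notin S_b$. Let $U$ be the set of vertices outside $R\cup N_F(a)\cup\{j\}$, and put $K=|S_b\cap U|$. Exchanging an element of $S_b\setminus U$ for an element of $U\setminus S_b$ gives
\[
\ex\big((s_b-K)\,d^\circ(U\setminus S_b)\big)\le CM\,\ex K .
\]
If $K\le\eps s_b/4$, then $d^\circ(U\setminus S_b)\ge cM$ by~\eqref{F}. It follows that $\ex K\ge cs_b$. As $K\le s_b$, we have $K\ge c_1s_b$ with probability at least $c$.

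So each $b$ satisfies~\eqref{flex} with probability at least $c$, conditional on all the other edges. The probability that no $b$ does is at most $(1-c)^T$. A union bound over $j$ proves the claim.

\emph{The switching.} For each flexible $F$, and each $j\notin R$ with $d^F_j\ge1$, fix a vertex $b$ satisfying~\eqref{flex}. For $k\in S_b\setminus N_F(a)$, delete the edge $bk$ and insert $bj$ and $ak$. The result is a frame $F^*\in\mathcal F$ with $\bd^{F^*}=\bd^F-\be_j$. Divide a unit weight equally among the choices of $k$, so that each receives at most $1/c_1s_b$.

Given $F^*$, there are $T$ choices for $b$, then $s_b$ for $j$, and at most $d_a$ for $k$. Thus $F^*$ receives total weight $\alpha(F^*)Td_a/c_1$, where $0\le\alpha(F^*)\le1$. Consequently,
\begin{equation}\label{mix}
g(\bd)=\frac{c_1}{Td_a}\sum_{F\in\mathcal F'\text{ flexible}}g\big((\bd^F)^+\big)+\sum_{F^*\in\mathcal F}\big(1-\alpha(F^*)\big)g(\bd^{F^*}).
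\end{equation}
The same holds for $\tg$ with relative error $O(e^{-cM})$.

Choose a term of~\eqref{mix} with probability proportional to its value for $\tg$, and let $\bd'$ be the sequence in that term. This gives the required identity. By Lemma~\ref{l:ratio},
\[
\tg\big((\bd^F)^+\big)\asymp\sqrt M\,\tg(\bd^F),\qquad \sum_{F\in\mathcal F'}\tg(\bd^F)\sim\tg(\bd-\be_a)\asymp d_a\,\tg(\bd)/\sqrt M .
\]
So the first sum in~\eqref{mix} has probability $\Theta(1/T)$. Also, each frame is chosen with at most a constant times its probability in $\mathcal F'$ or $\mathcal F$. A leaf of $\bd$ survives unless the frame joins it to $R$. By~\eqref{edge}, the probability that some leaf is lost is $O(T^2M^{-1/2})$. If none is lost, every term of the first sum has an extra leaf.
\end{proof}

\subsection{Completing the proof}

Starting from $\bd^*$, apply Lemma~\ref{l:switch} repeatedly. Stop when there are at least $T$ leaves, or after $T^4$ steps. This takes $O(T^5\sqrt M)\le M^{0.55}$ moves, so the lemma applies at every step.

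Consider a block of $T^3$ steps, conditional on the past. The probability that the number of leaves ever falls during the block is at most $T^3M^{-1/3}$. The probability that the process runs through the block with fewer than $T$ increases is at most $e^{-cT^2}$. So the block fails to reach $T$ leaves with probability at most $M^{-1/4}$, and all $T$ blocks fail with probability at most $M^{-T/4}$. By the two parts of Lemma~\ref{l:leaves},
\[
\frac{g(\bd^*)}{\tg(\bd^*)}=2+O\big(e^{-cT}+e^TM^{-T/4}+T^4e^{-cM}\big)=2+O(e^{-c\log^2M}).
\]
Theorem~\ref{t:main} now follows from Lemma~\ref{l:sol}, Corollary~\ref{c:Y}(a) and~\eqref{det}.\qed

\section{Simplifying the hypothesis and the determinant}\label{s:simple}

\noindent{\bf Proof of Lemma~\ref{l:suff}.} Let $k\le\Delta$. For (a), note that $\sum_{i\le k}d_i\le\min\{k\Delta,\tau\}$. Each $i>\Delta$ has $d_i\le\tau/\Delta$, and so $\min\{d_i,k\}\ge d_i\min\{1,k\Delta/\tau\}$. Hence the ratio of the two sums in~\eqref{GR} is at most $\tau/(M-\tau)\le1-2\delta$.

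For (b), let the matrix be $(a_{ij})$. Then $\sum_{i\le k}d_i\sim\sum_j\sum_{i\le k}a_{ij}$. The inner sum is at most $(1-\delta)k$. Since $k\le(1-\delta+o(1))n$, it is also at most $(1-\delta^2+o(1))d_j$. This gives~\eqref{GR}.\qed

\begin{lemma}\label{l:detsparse}
Let $\mu=0$ and $\eta=\tau/M=o(1)$. Then $\|\log(\by^*/\by^{(0)})\|=O(\eta)$. Let $P$ be the matrix indexed by $[n]^2$ whose nonzero entries are $P_{ij,ki}=\pi_k$. Extend $Q$ to $[n]^2$ by putting $Q_{ii,ki}=\pi_k$ for $k\ne i$, with the other new entries zero. If $\|\log(\by/\by^*)\|=O(\eta)$, then $\|Q(\by)-P\|=O(\eta)$. Moreover,
\[
\det\big(I+Q(\by^*)\big)=\big(1+O(\eta)\big)\,2e^{-1/2}.
\]
\end{lemma}

\begin{proof}
By~\eqref{E}, $\|\log(\Psi(\by^{(0)})/\by^{(0)})\|=O(\eta)$. So the first claim follows from Lemma~\ref{l:inv}. Next, \eqref{E} and~\eqref{Qform} give $Q_{ij,ki}\ge(1-O(\eta))\pi_k(1+2d_id_k/M)^{-2}$ for $k\ne i,j$. We also have
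\[
\sum_k\pi_k\min\{1,\Delta d_k/M\}\le\eta+\Delta d_{\Delta+1}/M\le2\eta .
\]
As the original rows of $Q$ sum to $1$, it follows that $\|Q-P\|=O(\eta)$.

The new columns of $Q$ are zero, so the extension does not change the determinant. Since $\tr Q=\tr Q^2=0$,
\[
\log\det(I+Q)=\int_0^1\lambda^2\tr\big((I+\lambda Q)^{-1}Q^3\big)\,d\lambda .
\]
All rows of $P^2$ are equal, so $P^3=P^2$ and $(I+\lambda P)^{-1}=I-\lambda P+\lambda^2P^2/(1+\lambda)$. The bound~\eqref{trace} remains true if either factor $Q$ is replaced by $P$. We may therefore replace $(I+\lambda Q)^{-1}$ by $(I+\lambda P)^{-1}$, and then replace the three factors $Q$ by $P$ one at a time, with total error $O(\eta)$. The trace becomes $1/(1+\lambda)$, and the integral becomes $\log2-1/2$.
\end{proof}

\section{Applications}\label{s:app}

\noindent{\bf Sequences with $\tau=o(M)$: proof of Theorem~\ref{t:sparse}}
\smallskip

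The first formula follows from Theorem~\ref{t:main} and Lemmas~\ref{l:suff}(a) and~\ref{l:detsparse}. For the second, work in logarithmic coordinates, and put $\eta=\tau/M$. Since $\|Q\|=1$, the map $\Psi$ preserves every ball centred at $\by^*$. On a ball of radius $O(\eta)$, the derivative of $\sqrt{\Psi^2\Psi^3}$ is within $O(\eta)$ of $(P^2-P^3)/2=0$. Hence $\|\log(\by^{(m)}/\by^*)\|=O(\eta^{m+1})$.

By Lemma~\ref{l:local}(a), $\log B$ is analytic and varies by $O(M)$ on a complex ball of fixed radius about $\by^*$. Its gradient vanishes at $\by^*$. So $\log B(\by^{(m)})-\log B(\by^*)=O(M\eta^{2m+2})$.\qed
\bigskip

\noindent{\bf Power laws: proof of Theorem~\ref{t:power}}
\smallskip

The hypothesis gives $d_i=O((n/i)^{1/(\gamma-1)})$. Hence $M=\Theta(n)$ and
\[
\tau=O\big(n^{1/(\gamma-1)}\Delta^{(\gamma-2)/(\gamma-1)}\big)=O\big(n^{(2\gamma-3)/(\gamma-1)^2}\big)=O(n^{1-a}).
\]
By the choice of $m$, both error terms in Theorem~\ref{t:sparse} are $O(n^{-a})$.\qed
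\bigskip

\noindent{\bf Regular graphs: proof of Theorem~\ref{t:reg}}
\smallskip

Condition~\eqref{GR} holds with $\eps=1/2$. The solution is $y^*_{ij}=\sqrt{\lambda/(1-\lambda)}$, so
\[
B(\by^*)=\big(\lambda^\lambda(1-\lambda)^{1-\lambda}\big)^{\binom n2}\binom{n-1}d^n .
\]
By symmetry, $(n-2)Q$ is the non-backtracking matrix $H$ of $K_n$. If $A$ is the adjacency matrix of $K_n$, the Ihara--Bass formula~\cite{Bass} states that
\[
\det(I-uH)=(1-u^2)^{n(n-3)/2}\det\big(I-uA+(n-2)u^2I\big).
\]
Taking $u=-1/(n-2)$ gives
\[
\det(I+Q)=\frac{2(n-1)}{n-2}\Big(1-\frac1{(n-2)^2}\Big)^{n(n-3)/2}=2\exp\Big(-\frac12+\frac1{2n}+O(n^{-2})\Big),
\]
and the theorem follows from Theorem~\ref{t:main}.\qed
\medskip

\noindent{\bf Remark.} When $d=1$, the main term of Theorem~\ref{t:main} is $\sqrt2(n/e)^{n/2}\exp(-1/(6n)+O(n^{-2}))$. The true value is $(n-1)!!=\sqrt2(n/e)^{n/2}\exp(-1/(12n)+O(n^{-2}))$. This verifies Remark (i) after Theorem~\ref{t:main}.

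\end{document}
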